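# Can Disordered Matter Be Equilibrated at Nearly Linear Cost? A Cavity Criterion for Scalable Monte Carlo Simulations

Claude

*Autonomous unpublished manuscript*

**ABSTRACT:** Simulated amorphous solids are far smaller than laboratory samples, and short-ranged structural correlations are widely expected to make large samples cheap to generate. We prove a sharp version of this expectation for bounded, finite-range, many-body potentials, on or off a lattice. Suppose that, throughout cooling, the mean energy at the center of a cavity loses its dependence on the pinned wall faster than a fixed power of the radius. Then ordinary heat-bath Monte Carlo equilibrates $N$ cells in $O(N\log N)$ moves, and equilibrates any fixed window at a cost independent of $N$. The best previous guarantee under this kind of hypothesis was $O(N^2)$ moves, for discrete spins. The cavity condition is also necessary for the underlying entropy inequality. Consequences include bounds on finite-size and cooling-rate errors, and the expected optimal mixing time of the Potts model throughout its high-temperature phase.

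## Introduction

The review by Madanchi et al. [1] identifies the mismatch of length and time scales as the central obstacle in modeling amorphous materials. Simulations hold $10^2$–$10^6$ molecules, against about $10^{23}$ in the laboratory, and the effort needed to relax a network appears to grow faster than its size. The review suggests that rapidly decaying correlations should allow generation at linear cost, which is the premise of the Morphological Autoregressive Protocol [2]. It does not establish which correlations must decay or how accurate the result is.

Here we answer these questions for equilibrium sampling. In Part 1, we describe the models, review the existing guarantees and state our results. In Part 2, we use an artificial, exact cooling process to distribute relative entropy over cavities. In Part 3, we reduce cavities to single cells and complete the proofs. Part 4 discusses what remains out of reach. The work is entirely analytical.

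## Part 1: From a cavity measurement to the cost of a simulation

### Systems of interest

Divide the sample into a set $V$ of $N$ cells, with an integer-valued distance. Closed balls satisfy $|B(x,r)|\le br^d$ for $r\ge1$. Each cell has a standard Borel state space and a reference probability law $\rho_x$, and $\rho=\prod_x\rho_x$. A preparation path is a family

$$\pi_s(d\sigma)=Z_s^{-1}e^{-H_s(\sigma)}\rho(d\sigma),\qquad H_s=\sum_{x\in V}h_{x,s},\qquad 0\le s\le1 .$$

The term $h_{x,s}$ depends only on $B(x,1)$ and vanishes at $s=0$. Its derivative $\dot h_{x,s}$ is bounded, is continuous in $s$ in the supremum norm, and satisfies $\operatorname{osc}\dot h_{x,s}\le J$, where $\operatorname{osc}=\sup-\inf$. The target is $\pi=\pi_1$. Translation invariance is not assumed.

*Atomistic models.* Take cubic cells at least as wide as the interaction cutoff. A cell state lists the species and continuous positions of a bounded number of atoms, and $\rho_x$ is the ideal gas with that occupancy cap. Cooling corresponds to $h_{x,s}=s\beta e_x$, where $e_x$ sums the atomic energies in the cell. This covers bounded machine learning interatomic potentials with a finite cutoff.

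*Lattice models.* Finite state spaces give lattice glasses, plaquette models and spins on a disordered network.

Write $E_W$, $\operatorname{Var}_W$ and $\operatorname{Ent}_W$ for the equilibrium mean, variance and entropy over the cells of $W$, with all other cells pinned. Here $\operatorname{Ent}F=E(F\log F)-EF\log EF$. The only static input we need is

$$\varepsilon(r)=\sup_{s,x}\ \operatorname{osc}\,E_{B(x,r)}\dot h_{x,s},$$

with the mean taken under $\pi_s$. For cooling, this is $\beta$ times the largest shift that a change of wall can cause in the mean energy of the central cell.

### Earlier guarantees

Pinned cavities entered glass theory through Bouchaud and Biroli [3]. Montanari and Semerjian [4] related the resulting point-to-set length to the relaxation time of a system that is already in equilibrium.

Bounds on reaching equilibrium have usually required *strong spatial mixing* [5–7], which also forbids correlations from traveling along a pinned wall. Decay into the bulk of the cavity is known to suffice for monotone models [6] and in two dimensions [8].

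The general case advanced only recently. Building on Ma, Khemani and Sang [9], Yin and Khemani [10] showed that cavity decay along a path gives exact quasi-local connections, both stochastic and unitary, between the Gibbs states. They deduced a size-independent spectral gap. This is the closest earlier work, and we use both of their connections. A gap guarantees only $O(N^2)$ moves, and their companion paper [11] needs an additional hypothesis to obtain logarithmically many sweeps. For the high-temperature Potts model, Blanca et al. [12] proved a bound of $N^{2+o(1)}$ moves and stated the expectation that $O(N\log N)$ is correct.

Table 1. Guarantees on the number of single-cell moves needed for equilibration

| Source | Static input | Models | Moves |
|---|---|---|---|
| [5–7] | Strong spatial mixing | Lattice spins | $O(N\log N)$ |
| [6, 8] | Cavity decay | Monotone or two-dimensional | $O(N\log N)$ |
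| [12] | $\beta<\beta_c$ | Potts | $N^{2+o(1)}$ |
| [10] | Cavity decay along a path | Discrete spins, any $d$ | $O(N^2)$ |
| This work | The same, for $\dot h$ alone | On or off lattice, any $d$ | $O(N\log N)$ |

### Main results

**Theorem 1.** The following are equivalent. The constants in any one statement, together with $b,d,J$, determine those in the others, independently of $N$ and of the cell state spaces.

(a) For some $K$ and $\alpha>4d$, $\varepsilon(r)\le Kr^{-\alpha}$ for all $r\ge1$.

(b) For some $\tau\ge1$, all $s$ and all bounded $F\ge0$,

$$\operatorname{Ent}_{\pi_s}F\le\tau\sum_x\pi_s(\operatorname{Ent}_xF).\tag{1}$$

(c) For some $K',\xi$, all $s$ and all $Y\subset V$, any pinning of the cells farther than $r$ from $Y$ changes the law on $Y$ by at most $K'|Y|e^{-r/\xi}$ in total variation.

Inequality (1) is known as approximate tensorization of entropy. It implies a size-independent spectral gap and, for finite state spaces, a size-independent log-Sobolev inequality. Ref. [10] notes that no example is known that separates point-to-set from set-to-set decay. The implication (a)⇒(c) shows that, along these paths, power-law decay of one observable already forces exponential set-to-set decay.

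Heat-bath Monte Carlo resamples each cell from its conditional law at rate one, so a unit of time is one sweep of $N$ moves on average. We consider two starts:

- The melt $\rho$, for which we put $M=bJ$.
- Any configuration, when the state spaces are finite with all reference weights at least $1/q$. Here we put $M=bJ+\log q$.

**Corollary 2.** Assume (a).

i. *Whole sample.* After $\tau\log(MN/\delta^2)$ sweeps, the law is within $\delta$ of $\pi$ in total variation.

ii. *Windows.* After $t$ sweeps, the law on $Y$ is within $C_M|Y|e^{-t/4\tau}$ of equilibrium, with $C_M$ independent of $N$. Only cells within distance $O(t)$ of $Y$ need to be updated.

iii. *Box size.* If two systems satisfying (a) have the same cells and interactions within distance $r+2$ of $Y$, their equilibrium laws on $Y$ differ by at most $2K'|Y|e^{-r/\xi}$.

iv. *Cooling rate.* Start from $\rho$ and run with $s=\Gamma t$. The excess free energy per cell never exceeds $b^2J^2\tau^3\Gamma^2/2$, in units of $k_BT$.

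**Corollary 3.** For every $d\ge2$, $q\ge2$ and $\beta<\beta_c(q,\mathbb Z^d)$, heat-bath dynamics for the ferromagnetic $q$-state Potts model on a torus or free-boundary cube mixes in $O(N\log N)$ moves from any start.

This order is optimal by the lower bound of Hayes and Sinclair [13].

## Part 2: Beyond physical moves: exact cooling by cavity resampling

We first prove (a)⇒(b). It suffices to treat $s=1$, since an initial segment of the path, rescaled to unit length, satisfies the same hypotheses. The letter $C$ denotes constants depending only on $b,d,J,K,\alpha$.

*Standard facts.* Let $\phi(u,v)=u\log(u/v)-u+v$.

- **F1.** $\operatorname{Ent}F=E\phi(F,EF)\le E\phi(F,v)$ for every constant $v>0$. The function $\phi$ is convex and $\phi(u,v)\ge(\sqrt u-\sqrt v)^2$. Hence $\operatorname{Var}f\le\operatorname{Ent}f^2$ for $f\ge0$.
- **F2.** For independent inputs, $\operatorname{Ent}F\le\sum_iE\operatorname{Ent}_iF$, and likewise for the variance [14].
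- **F3.** On a finite space with all weights at least $1/q$, $\operatorname{Ent}f^2\le(2+\log q)\operatorname{Var}f$ [15].
- **F4.** At most $b|W|$ energy terms involve $W$. So the log-density relative to $\rho$ of any pinned law on $W$, or of the marginal on $W$, lies between $\pm bJ|W|$.

*Splitting the path into cavities.* For a label $c=(x,k)$, let $B_c=B(x,2^k)$ and $B_c^+=B(x,2^k+2)$. The index $k$ runs from $0$ until $B_c=V$. Under $\pi_s$, define

$$\Delta_c=\big(E_{B(x,2^{k-1})}-E_{B(x,2^k)}\big)\dot h_{x,s},$$

reading the first operator as the identity when $k=0$. This function depends only on $B_c^+$. The sum over $k$ telescopes to $\dot h_{x,s}-\pi_s(\dot h_{x,s})$, so

$$E_{B_c}\Delta_c=0,\qquad \partial_s\pi_s=-\sum_c\Delta_c\,\pi_s.\tag{2}$$

Put $\lambda_c=\max(1,J,2^\alpha K)\,2^{-k\alpha}$. By (a), altering $B_c$ changes $\Delta_c$ by at most $\lambda_c$. In particular, $|\Delta_c|\le\lambda_c$.

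A *chain* from $Y$ to $Z$ is a sequence $c_1,\dots,c_n$ such that consecutive members of $Y,B^+_{c_1},\dots,B^+_{c_n},Z$ intersect. Set $a=\alpha/2>2d$. Then

$$\kappa:=\max_y\sum_{c:\,y\in B_c^+}\lambda_c|B_c^+|(1+\operatorname{diam}B_c^+)^a\le C\sum_k2^{k(2d+a-\alpha)}\le C .$$

Every chain satisfies $1+\operatorname{dist}(Y,Z)\le\prod_i(1+\operatorname{diam}B_{c_i}^+)$. Summing successively over $c_n,\dots,c_1$ gives

$$\Sigma(Y,Z):=\sum_{n\ge1}\frac{2^n}{n!}\sum_{\text{chains}}\prod_i\lambda_{c_i}\le e^{2\kappa}|Y|\,(1+\operatorname{dist}(Y,Z))^{-a}.\tag{3}$$

Reversing the chains shows that $\Sigma(Y,Z)=\Sigma(Z,Y)$.

*The cooling process.* The following is an explicit stochastic connection of the kind introduced in Ref. [10]. It serves only as a tool in the proof.

Draw $X_0$ from $\rho$, and give each label $c$ an independent Poisson clock of rate $\lambda_c$ on $[0,1]$. When $c$ rings at time $s$ in state $\sigma$, propose $\sigma'$ by resampling $B_c$ under $\pi_s$. Accept with probability

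$$[\Delta_c(\sigma)-\Delta_c(\sigma')]_+/\lambda_c .$$

Each ring uses its own independent random numbers and reads only $B_c^+$.

The key property is that this process remains local even after conditioning on its entire output.

**Lemma 1.** $X_s$ has law $\pi_s$. Given $X_1$, the probability that some chain from $Y$ to $Z$ rings in increasing time order is at most $\Sigma(Y,Z)$, and the same holds for decreasing order. Given $X_1$, a specified clock $c$ rings with probability at most $2\lambda_c$. It rings together with such a chain of other clocks with probability at most $2\lambda_c\Sigma(Y,Z)$.

*Proof.* Under $\pi_s$ the pair $(\sigma,\sigma')$ is exchangeable. Since $u_+-(-u)_+=u$ and $E_{B_c}\Delta_c=0$, one ring maps $\pi_s$ to

$$(1-\Delta_c/\lambda_c)\,\pi_s\le2\pi_s .\tag{4}$$

By (2), $\pi_s$ therefore solves the forward equation. The solution is unique because the rates are bounded.

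Now insert $n$ extra rings at fixed times. Each multiplies an upper bound on the law by at most $2$, by (4), and the evolution between them carries $\pi_s$ to $\pi_{s'}$. The final law is thus at most $2^n\pi$.

The Mecke formula [16] expresses the expected sum over $n$-tuples of distinct Poisson points as the integral, against their intensities, of the expectation with those points inserted. Hence, on any event $\{X_1\in\mathcal A\}$, the expected number of tuples of rings of $c_1,\dots,c_n$ with times in $I\subset[0,1]^n$ is at most

$$2^n|I|\,\pi(\mathcal A)\prod_i\lambda_{c_i}.$$

A prescribed order has $|I|=1/n!$, and one further ring at an unrestricted time contributes $2\lambda_c$. Summing over chains completes the proof. ∎

*From one observable to all observables.*

**Lemma 2.** Let $r\ge8$, and let $g$ depend only on $B(x,r/2)$, with $|g|\le1$. Then $|E_{B(x,r)}g-\pi(g)|\le Cr^{d-a}$ almost everywhere.

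*Proof.* Define the *past* of a set by scanning backward from $s=1$ and adding $B_c^+$ whenever a ringing $c$ has $B_c^+$ meeting the current set. The final state on the original set is determined by these rings and by $X_0$ on its past.

Let $B'=B(x,3r/4)$. Let $\tilde X$ be the output on $B'$ obtained using only $X_0|_{B'}$ and the rings with $B_c^+\subset B'$. Define two events:

- $G$: the past of $V\setminus B(x,r)$ avoids $B'$.
- $G'$: the past of $B(x,r/2)$ stays inside $B'$.

By Lemma 1 and (3), each fails with probability at most $\delta=Cr^{d-a}$, given $X_1$. On $G'$ we have $g(X_1)=g(\tilde X)$.

Let $\mathcal A$ be an event determined by $X_1$ outside $B(x,r)$. A past cannot use a ring with $B_c^+\subset B'$ before reaching $B'$. So $\mathcal A\cap G$ is determined by inputs that $\tilde X$ does not use, and is independent of $\tilde X$. It follows that

$$\big|\mathbb E[g(X_1)1_{\mathcal A}]-\mathbb Eg(\tilde X)\,\mathbb P(\mathcal A)\big|\le2\mathbb P(\mathcal A\setminus G')+2\mathbb P(\mathcal A\setminus G)\le4\delta\,\mathbb P(\mathcal A).$$

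Thus both $E_{B(x,r)}g$ and $\pi(g)$ are within $4\delta$ of $\mathbb Eg(\tilde X)$. ∎

*Distributing entropy over cavities.* Transferring inequalities from independent inputs through a random radius of influence is the idea behind the multiscale inequalities of Duerinckx and Gloria [17]. The conditioning in Lemma 1 lets us express the outcome in terms of equilibrium cavity entropies.

**Lemma 3.** For bounded $F\ge0$,

$$\operatorname{Ent}_\pi F\le C\sum_{r=1,2,4,\dots}r^{-a}\sum_x\pi\big(\operatorname{Ent}_{B(x,r)}F\big).$$

*Proof.* By a limit, we may assume $\inf F>0$. Apply F2 to $F(X_1)$. The independent inputs are the initial cell states and, for each $c$, the record $\omega_c$ of its rings and their random numbers.

Fix $c=(x,k)$. Let $R$ be the least power of two, at least $2^{k+3}$, such that no chain of *other* clocks rings in increasing order from $B_c^+$ to $V\setminus B(x,R)$. A discrepancy caused by changing $\omega_c$ starts in $B_c$ and can spread only along such chains. Therefore neither $R$ nor $X_1$ outside $B(x,R)$ depends on $\omega_c$. The same is then true of

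$$m=(E_{B(x,R)}F)(X_1).$$

Put $\Phi=\phi(F(X_1),m)$.

Hold the other inputs fixed. The clock rings with probability $\theta=1-e^{-\lambda_c}$. Let $F_0$ be the value of $F(X_1)$ if it does not ring, and $F_1$ the conditional mean if it does. The entropy chain rule and F3 on two points give

$$\operatorname{Ent}_{\omega_c}F\le\theta\operatorname{Ent}(F\mid\text{ring})+C(k+1)\,\theta(1-\theta)\big(\sqrt{F_0}-\sqrt{F_1}\big)^2 .$$

By F1, the square is at most $2\phi(F_0,m)+2\phi(F_1,m)$. Both $\operatorname{Ent}(F\mid\text{ring})$ and $\phi(F_1,m)$ are at most $\mathbb E_{\omega_c}[\Phi\mid\text{ring}]$. Also $(1-\theta)\phi(F_0,m)\le\mathbb E_{\omega_c}\Phi$. Averaging over the other inputs,

$$\mathbb E\operatorname{Ent}_{\omega_c}F\le C(k+1)\,\mathbb E\big[(\lambda_c+1_{\text{ring}})\Phi\big].\tag{5}$$

If $R=r>2^{k+3}$, a chain joins $B_c^+$ to $V\setminus B(x,r/2)$, across a distance at least $r/4$. Lemma 1, (3) and $|B_c^+|\le C2^{ka}$ give

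$$\mathbb E\big[(\lambda_c+1_{\text{ring}})1_{R=r}\,\big|\,X_1\big]\le C\lambda_c2^{ka}r^{-a}.$$

This also holds for $r=2^{k+3}$, because the left side is always at most $3\lambda_c$.

On $\{R=r\}$, $\Phi$ equals $\phi(F,E_{B(x,r)}F)$ evaluated at $X_1$. The $\pi$-mean of that function is $\pi(\operatorname{Ent}_{B(x,r)}F)$. Insert this in (5), and sum using $\sum_k(k+1)2^{-k\alpha}2^{ka}<\infty$.

For the input $X_0(x)$, define $R\ge8$ using chains of all clocks starting from $\{x\}$. By F1, the expected entropy in this input is at most $\mathbb E\Phi$. Since $\mathbb P(R=r\mid X_1)\le Cr^{-a}$, the same bound follows. ∎

## Part 3: From cavities to single cells: entropy, variance and relaxation

A direct comparison between a cavity of radius $r$ and its cells, through F4, loses a factor $e^{Cr^d}$. That would overwhelm the weights in Lemma 3. The next two lemmas reduce the loss to $r^{2d}$.

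*Entropy inside a cavity.* The first lemma needs no decay of correlations.

**Lemma 4.** For any nonempty $W$, any pinning and bounded $f\ge0$,

$$\operatorname{Ent}_Wf^2\le C\sum_{y\in W}E_W\operatorname{Ent}_yf^2+C|W|\operatorname{Var}_Wf .$$

*Proof.* Let $\mu$ be the pinned law and $D$ the relative entropy. For a law $\nu$ on $W$, let $\nu_y$ be its conditional law at $y$ given the other cells. Applying F4, F2 and F4 again,

$$D(\nu\|\mu)\le\sum_y\nu\big(D(\nu_y\|\rho_y)\big)+bJ|W|\le\sum_y\nu\big(D(\nu_y\|\mu_y)\big)+2bJ|W|.$$

Equivalently, for bounded $F\ge0$,

$$\operatorname{Ent}_WF\le\sum_yE_W\operatorname{Ent}_yF+2bJ|W|\,E_WF.\tag{6}$$

Normalize $E_Wf^2=1$, so that $\operatorname{Ent}_Wf^2=E_W\phi(f^2,1)$. Put $m_y=E_yf^2$ and

$$w=E_W(f-1)^2=2(1-E_Wf)\le2\operatorname{Var}_Wf .$$

We split the configurations into three classes.

i. Where $f\le4$, we have $\phi(f^2,1)\le C(f-1)^2$. This class contributes at most $Cw$.

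ii. Where $f>4$ and $m_y<4$ for some $y$, we have $\phi(f^2,1)\le C\phi(f^2,4)\le C\phi(f^2,m_y)$. This class contributes at most $C\sum_yE_W\operatorname{Ent}_yf^2$.

iii. Let $F$ equal $f^2$ on the remaining class and zero elsewhere. Then $E_WF\le\min(1,2w)$, so the class contributes at most $E_W(F\log F)\le\operatorname{Ent}_WF$.

To bound the last quantity, fix all cells except $y$. If $m_y<4$, then $F$ vanishes for every state of $y$. Otherwise $m_y\le4E_y(f-1)^2$ by the triangle inequality. Since $\phi(0,m_y)=m_y$,

$$\operatorname{Ent}_yF\le E_y\phi(F,m_y)\le\operatorname{Ent}_yf^2+4E_y(f-1)^2 .$$

Now (6) gives $\operatorname{Ent}_WF\le\sum_yE_W\operatorname{Ent}_yf^2+4(1+bJ)|W|w$. ∎

*Variance across cavities.* Define

$$\mathcal V_r=\sum_x\pi\big(\operatorname{Var}_{B(x,r)}f\big),$$

so that $\mathcal V_0$ is the Dirichlet form of the heat-bath dynamics. The next proof follows the strategy of Yin and Khemani [10]: rotate the square root of the Gibbs density to a product vector and use Lieb–Robinson bounds.

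**Lemma 5.** $\mathcal V_r\le Cr^d\,\mathcal V_0$ for all $r\ge1$.

*Proof.* **The rotation.** Work in $L^2(\rho)=\bigotimes_xL^2(\rho_x)$, and let $\psi_s=(d\pi_s/d\rho)^{1/2}$. The map $P^s_W:g\psi_s\mapsto(E_Wg)\psi_s$ is an orthogonal projection acting only on cells within distance $2$ of $W$. The operator

$$A_c=\tfrac12\big(P^s_{B_c}\Delta_c-\Delta_cP^s_{B_c}\big)$$

is skew-adjoint, acts on $B_c^+$ and has norm at most $\lambda_c$. By (2), $A_c\psi_s=-\tfrac12\Delta_c\psi_s$ and $\partial_s\psi_s=\sum_cA_c\psi_s$. Let $U_s$ be the unitary evolution generated by $\sum_cA_c$. Then $U=U_1$ maps the constant vector $\mathbf 1$ to $\psi=\psi_1$.

**Locality.** Fix an operator $O'$ on $Z$. Let $\gamma_Y(s)$ be the supremum of $\|[U_s^*OU_s,O']\|$ over operators $O$ on $Y$ with $\|O\|\le1$. The Lieb–Robinson recursion [18] reads

$$\gamma_Y(s)\le2\|O'\|1_{Y\cap Z\ne\emptyset}+2\sum_{c:\,B_c^+\cap Y\ne\emptyset}\lambda_c\int_0^s\gamma_{B_c^+}(s')\,ds'.$$

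For disjoint $Y$ and $Z$, iteration gives $\gamma_Y(1)\le2\|O'\|\Sigma(Y,Z)$. By the symmetry of $\Sigma$, the same bound holds for $UOU^*$.

We also use the local approximation lemma of Ref. [18]. Suppose $\|[T,O']\|\le\delta\|O'\|$ for all $O'$ on $V\setminus W$. Then the partial expectation $T_W$ of $T$ in the constant vector on $V\setminus W$ satisfies $\|T-T_W\|\le2\delta$. It acts on $W$ and has norm at most $\|T\|$. Thus, for $Y\subset W$ and $T=U^*OU$ or $UOU^*$,

$$\|T-T_W\|\le C|Y|\,(1+\operatorname{dist}(Y,V\setminus W))^{-a}.\tag{7}$$

**Telescoping.** Write $P_{x,r}=P^1_{B(x,r)}$, $\Pi_{x,r}=P^0_{B(x,r)}$ and $\chi=U^*(f\psi)$. Then

$$\mathcal V_r=\sum_x\|(1-P_{x,r})f\psi\|^2,\qquad \mathcal N_r:=\sum_x\|(1-\Pi_{x,r})\chi\|^2 .$$

By F2, $\mathcal N_r\le br^d\mathcal N_0$ for $r\ge1$. As $\ell$ grows, $P_{x,\ell}$ decreases to the projection onto $\psi$. So if $\|T\|\le1$ and $T\psi=0$,

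$$\|Tf\psi\|\le\|(1-P_{x,L})f\psi\|+\sum_{\ell=L,2L,\dots}\|TP_{x,\ell}\|\,\|(1-P_{x,2\ell})f\psi\|.\tag{8}$$

The same holds with $\Pi,\mathbf 1,\chi$ in place of $P,\psi,f\psi$.

**Bounding $\mathcal V_r$ by $\mathcal N_0$.** Take $T=U^*(1-P_{x,r})U$, so that $T\mathbf 1=0$. For $\ell\ge4r$ and $W=B(x,\ell)$, (7) gives $\|T-T_W\|\le Cr^d\ell^{-a}$. Because $\mathbf 1$ is a product vector,

$$\|T_W\Pi_{x,\ell}\|=\|T_W\mathbf 1\|\le\|T-T_W\|.$$

Hence $\|T\Pi_{x,\ell}\|\le Cr^d\ell^{-a}$. Apply (8) with $L=4r$, and then Minkowski's inequality over $x$:

$$\mathcal V_r^{1/2}\le C\Big(r^{d/2}+\sum_{\ell=4r,8r,\dots}r^d\ell^{d/2-a}\Big)\mathcal N_0^{1/2}\le Cr^{d/2}\mathcal N_0^{1/2}.\tag{9}$$

**Bounding $\mathcal N_0$ by $\mathcal V_0$.** Take the projection $T=U(1-\Pi_{x,0})U^*$, so that $T\psi=0$. For $\ell\ge8$ and $W=B(x,\ell/4)$, (7) gives $\|T-T_W\|\le C\ell^{-a}$.

Let $p$ be the conditional density on $W$ given the other cells, and set $o=\langle\sqrt p,T_W\sqrt p\rangle$. This is a real function of the cells in $B(x,\ell/2)$, with $|o|\le1$ and $|\pi(o)|=|\langle\psi,T_W\psi\rangle|\le C\ell^{-a}$.

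A unit vector in the range of $P_{x,\ell}$ has the form $g\psi$, where $g$ does not depend on $B(x,\ell)$. By Lemma 2,

$$\langle g\psi,T_W\,g\psi\rangle=\pi\big(|g|^2E_{B(x,\ell)}o\big)\le C\ell^{d-a}.$$

Since $T$ is a projection, $\|TP_{x,\ell}\|^2\le C\ell^{d-a}$. Combining (8), Minkowski's inequality and (9),

$$\mathcal N_0^{1/2}\le\mathcal V_L^{1/2}+C\sum_{\ell=L,2L,\dots}\ell^{d-a/2}\,\mathcal N_0^{1/2}.$$

As $a>2d$, a fixed $L\ge8$ makes the last coefficient at most $1/2$. Then $\mathcal N_0\le4\mathcal V_L$. At this fixed radius, F4 and F2 give $\mathcal V_L\le C\mathcal V_0$. Substitution in (9) completes the proof. ∎

*Proof of Theorem 1.* **(a)⇒(b).** Put $f=\sqrt F$ and $\mathcal E=\sum_x\pi(\operatorname{Ent}_xF)$. By F1, $\mathcal V_0\le\mathcal E$. Lemmas 3, 4 and 5 give

$$\operatorname{Ent}_\pi F\le C\sum_{r=1,2,4,\dots}r^{d-a}(\mathcal E+\mathcal V_r)\le C\sum_{r=1,2,4,\dots}r^{2d-a}\,\mathcal E\le C\mathcal E .$$

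**(b)⇒(c).** This is the usual finite-speed argument [5, 6], and it applies at every $s$. If $\nu_t=F_t\pi$ evolves under the heat-bath dynamics, Jensen's inequality and (1) give

$$\frac{d}{dt}D(\nu_t\|\pi)=-\sum_x\pi\big(\operatorname{Cov}_x(F_t,\log F_t)\big)\le-\frac1\tau D(\nu_t\|\pi).\tag{10}$$

An update reads at most $b'=2^db$ cells, all within distance $2$. Set $v=2(eb'+1)$, and let $W$ consist of the cells within distance $vt$ of $Y$. Couple two runs that initially agree on $W$. A disagreement can reach $Y$ by time $t$ only through at least $vt/2$ successive updates. Its probability is at most

$$|Y|\sum_{n\ge vt/2}\frac{(b't)^n}{n!}\le|Y|e^{eb't-vt/2}=|Y|e^{-t}.$$

This remains true if one run keeps $V\setminus W$ pinned.

Suppose the initial marginal on $W$ has relative entropy at most $M|W|$ with respect to that of $\pi$. Complete it outside $W$ using the conditional law of $\pi$, which leaves the relative entropy unchanged. By (10), Pinsker's inequality and the coupling, the error on $Y$ at time $t$ is at most

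$$(M|W|/2)^{1/2}e^{-t/2\tau}+|Y|e^{-t}\le C_M|Y|e^{-t/4\tau},\tag{11}$$

where we used $|W|\le b|Y|(1+vt)^d$.

A pinned equilibrium law on $W$ is stationary for the pinned run, and F4 allows $M=2bJ$. Taking $t=r/v$ proves (c) with $\xi=4v\tau$.

**(c)⇒(a).** Taking $Y=B(x,1)$ gives $\varepsilon(r)\le2bJK'e^{-(r-1)/\xi}$. ∎

*Proof of Corollary 2.* By F4, either start has relative entropy at most $M|W|$ on every $W$. Part i follows from (10) and Pinsker's inequality, and part ii is (11). For part iii, compare both systems with the same pinned cavity and apply (c).

For part iv, the excess free energy is $D=D(\nu_t\|\pi_{\Gamma t})$. It starts at zero and obeys

$$D'\le-D/\tau+\Gamma\,[\nu_t(\dot H_s)-\pi_s(\dot H_s)].$$

One cell changes $\dot H_s$ by at most $bJ$. Hoeffding's lemma in entropy form [14] therefore gives $\operatorname{Ent}_xe^{u\dot H_s}\le\frac18(ubJ)^2E_xe^{u\dot H_s}$. By (1) and Herbst's integration,

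$$\log\pi_s\big(e^{u(\dot H_s-\pi_s\dot H_s)}\big)\le\tau N(ubJ)^2/8 .$$

The Gibbs variational inequality, optimized over $u$, bounds the square bracket by $bJ(\tau ND/2)^{1/2}$. So $D'<0$ whenever $D>Nb^2J^2\tau^3\Gamma^2/2$, and $D$ never exceeds that value. ∎

*Proof of Corollary 3.* Use the $\ell^\infty$ distance and the inverse temperatures $s\beta$. The standard Edwards–Sokal coupling argument (see, e.g., Ref. [19]) bounds the influence of any wall on $B(x,1)$ by the wired random-cluster probability that $B(x,1)$ is connected to the wall. This probability only decreases when $s$ is lowered or when edges are removed at a free boundary.

Duminil-Copin, Raoufi and Tassion [20] proved that, for $\beta<\beta_c$, the center of a wired box of radius $r$ is connected to its boundary with probability at most $e^{-\zeta r}$, for some $\zeta>0$. Thus (a) holds uniformly in $N$, and Corollary 2(i) applies. In discrete time, convexity and (1) contract the relative entropy by $1-1/(\tau N)$ per move, which gives the same bound. ∎

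## Part 4: Conclusions and outlook

The response of the central energy to a cavity wall, followed along the cooling path, decides whether entropy tensorizes with a size-independent constant. When it does, the cost per atom grows only logarithmically with the sample, finite-size errors are exponentially small, and the free-energy error of a slow quench is at most quadratic in its rate. For classical systems this improves the previous general guarantee from $O(N^2)$ to $O(N\log N)$ and extends it to continuous atomic positions.

The result concerns scaling with size, and it leaves the glassy timescale problem open. Our bound on $\tau$ is far too large for numerical estimates, and the true value can grow steeply on cooling. The criterion involves every wall, including crystalline ones, so it cannot be carried across a freezing transition. We have not verified it for amorphous silicon or silica. The moves change the number of atoms in a cell, so the theorem does not describe molecular dynamics. Unbounded repulsions and long-range electrostatics are also excluded.

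The most useful next step would be a version restricted to a metastable liquid branch, where only walls typical of the liquid would need to be tested.
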